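\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\vol}{\operatorname{Vol}}
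\newcommand{\stabsys}{\operatorname{stabsys}}
\newcommand{\diam}{\operatorname{diam}}

\title[Torus stability without Ricci bounds]{Torus stability without a Ricci curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $g_i$ be metrics on the $n$-torus, $n\ge3$, with volumes bounded above and first stable systoles bounded below. Suppose that the negative part of the scalar curvature tends to zero in $L^{n/2}$. We show that, after passing to a subsequence and removing domains whose boundary areas tend to zero, the tori converge to a flat torus in the measured Gromov--Hausdorff topology. No bound on the Ricci curvature, diameter, isoperimetric constant or entropy is assumed. Under a Ricci lower bound nothing needs to be removed, and we obtain the theorem of Bryden and Xie and a conjecture of Honda, Ketterer, Mondello, Perales and Rigoni.
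\end{abstract}
\maketitle

\section{Introduction}
A lower bound on scalar curvature says little about a metric locally, yet it can determine the metric globally. The basic example is the Torus Rigidity Theorem of Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL}: a metric of nonnegative scalar curvature on $\T^n$ is flat. Gromov \cite{Gro14} conjectured that this theorem is stable, so that suitably normalized tori with $\Scal\ge-\eps$ subconverge to flat tori in a weak sense as $\eps\to0$. See \cite{Sor} for a survey.

The convergence has to be weak. One can attach bubbles and wells to a flat torus with an arbitrarily small loss of scalar curvature. One can also distort its distances along thin tubes, as shown by Lee--Naber--Neumayer \cite{LNN} and Kazaras--Xu \cite{KX}. The known results exclude some of these examples by an additional hypothesis. There are theorems for special classes of metrics, such as \cite{CL1,CL2}, and under an entropy bound \cite{LNN}. In dimension three, Stern's inequality \cite{Stern} gives stability under integral Ricci bounds \cite{ABK} and under a Ricci lower bound \cite{HKMPR}. The following recent theorem holds in all dimensions. We write $\Scal^-=\max\{-\Scal,0\}$.

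\begin{theorem}[Bryden--Xie \cite{BX}]\label{thm:BX}
Let $g_i$ be metrics on $\T^n$ with $\stabsys_1(g_i)\ge\sigma>0$, $\diam(g_i)\le D$ and $\Ric_{g_i}\ge-K$. If $\|\Scal^-_{g_i}\|_{L^1}\to0$, then a subsequence converges to a flat torus in the measured Gromov--Hausdorff topology.
\end{theorem}

A different approach is to allow all these examples and to remove a set with small boundary area. Dong and Song \cite{DS} proved the stability of the Positive Mass Theorem in this sense in dimension three. Wang and Zhang \cite{WZ} extended their theorem to all dimensions. For tori, Bryden and Chen \cite{BC} obtained this kind of convergence in dimension three, for a family of metrics with isoperimetric and systolic bounds and with $\Scal^-\to0$ in $L^2$.

Our main result gives it in all dimensions, assuming only a normalization. For a domain $\Omega$, let $\hat d_g$ denote the length metric of $(\Omega,g)$.

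\begin{theorem}\label{thm:main}
Let $n\ge3$ and $\sigma,V>0$, and let $g_i$ be Riemannian metrics on $\T^n$ such that
\begin{enumerate}[(a)]
\item $\stabsys_1(g_i)\ge\sigma$;
\item $\vol_{g_i}(\T^n)\le V$.
\end{enumerate}
Suppose that $\|\Scal^-_{g_i}\|_{L^{n/2}(g_i)}\to0$. Then, after passing to a subsequence, there are a flat metric $g_\infty$ on $\T^n$ and compact connected domains $\Omega_i\subset\T^n$ with smooth boundary such that $\operatorname{Area}_{g_i}(\partial\Omega_i)\to0$ and
\[
(\Omega_i,\hat d_{g_i},\mathrm{vol}_{g_i})\longrightarrow(\T^n,d_{g_\infty},\mathrm{vol}_{g_\infty})
\]
in the measured Gromov--Hausdorff topology. The approximations can be taken to be smooth embeddings $\Phi_i:\Omega_i\to\T^n$ with $\sup_{\Omega_i}|\Phi_i^*g_\infty-g_i|_{g_i}\to0$.
\end{theorem}

The curvature hypothesis holds in particular if $\Scal_{g_i}\ge-\eps_i\to0$. For flat metrics, (a) and (b) are Mahler's compactness criterion, so neither can be dropped. A round sphere attached by a thin neck shows that the excision is necessary, and that the removed volume need not tend to zero. The theorem is qualitative: we do not obtain a rate of convergence. Its proof applies to all closed spin manifolds with uniformly Lipschitz maps of nonzero degree to $\T^n$; see Theorem~\ref{thm:general}.

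\begin{corollary}\label{cor:main}
Let $n\ge3$, and let $g_i$ be metrics on $\T^n$.
\begin{enumerate}[(1)]
\item If the $g_i$ are as in Theorem~\ref{thm:main} and their Cheeger constants have a positive lower bound, then $\vol_{g_i}(\T^n\setminus\Omega_i)\to0$.
\item If $\Ric_{g_i}\ge-K$, $\diam(g_i)\le D$, $\vol_{g_i}(\T^n)\ge v_*>0$ and $\|\Scal^-_{g_i}\|_{L^1}\to0$, then a subsequence of $(\T^n,g_i)$ converges to a flat $n$-torus in the measured Gromov--Hausdorff topology.
\end{enumerate}
\end{corollary}

Part (2) is the convergence conjectured in the introduction of \cite{HKMPR}. It contains Theorem~\ref{thm:BX} for $n\ge3$, since a lower bound on the stable systole gives one on the volume.

The proof of Theorem~\ref{thm:main} has to overcome two difficulties that do not occur for the Positive Mass Theorem. The first is that there is no distinguished end. Harmonic spinors and ground states may concentrate on a bubble of slightly negative scalar curvature, and then they say nothing about the rest of the torus. We use instead an integral form of Gromov's cube inequality (Theorem~\ref{thm:cube}), which tolerates a curvature deficit on a set of small volume. We deform the metric along graphs of circle-valued functions $u^1,\dots,u^n$, so that their Hessians appear as a gain in scalar curvature. The cube inequality, averaged over the position of the cube, shows that the region where this gain is felt has degree zero. This produces a domain with small boundary on which $u=(u^1,\dots,u^n)$ is locally almost an isometry to a flat torus.

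The second difficulty is that this domain could be a branched cover of the flat torus, with the branch locus hidden in the removed set and with branching at arbitrarily small scales. We exclude this with the Dirac operator. The Lichnerowicz formula forces a spectral gap for a harmonic oscillator on the domain at every scale, and this gap separates the sheets.

Several ingredients come from earlier work. The cube inequality and $\mu$-bubbles are due to Gromov \cite{Gro23}; see \cite{BZ,Bi} for singular dimension descent and the cube inequality in high dimensions. Our treatment of singular hypersurfaces follows the conformal blow-up of Brendle--Wang \cite{BW} and Bi--Hao--He--Shi--Zhu \cite{BHHSZ}. The closest result to Theorem~\ref{thm:cube} that we know is the degree estimate for maps to cubes in \cite{OAI}, which uses families of $\mu$-bubbles and also moves the map near the singular set. Lemma~\ref{lem:graph} is a variant of the Schoen--Yau graph identity \cite{SY81}, whose measure-preserving form is used in \cite{OAI}. Minimal graphs were used to control Hessians in \cite{WZ}. Lemma~\ref{lem:length} is a torus version of the excision argument of \cite{DS}. We prove all these statements in the form that we need.

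Section~\ref{sec:background} collects background material, and Section~\ref{sec:cube} proves the cube inequality. Section~\ref{sec:forms} constructs the almost flat domain, and Section~\ref{sec:dirac} extracts a single sheet from it. Section~\ref{sec:stability} completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Background}\label{sec:background}

\begin{notation}
We write $|F|$ for volume and $|\partial F|$ for the $(n-1)$-dimensional Hausdorff measure of the topological boundary. For a map $f$, $|df|$ is the operator norm. If $f$ maps to $\T^n=\R^n/\Z^n$, then $J_f$ is its signed Jacobian. When we work with a sequence we usually omit the index $i$. Constants $C,c>0$ are then independent of $i$, and $o(1)$ tends to zero as $i\to\infty$. We pass to subsequences freely.
\end{notation}

\begin{definition}
The stable norm of a nonzero class $\alpha\in H_1(\T^n;\Z)$ is $\lim_{k\to\infty}\ell(k\alpha)/k$, where $\ell$ denotes the least length of a loop in a class. Its minimum over such $\alpha$ is $\stabsys_1(g)$.
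\end{definition}

The stable norm is dual to the comass norm, so lattice duality gives the following.

\begin{lemma}[{\cite[Section 3]{BX}}]\label{lem:map}
If $\stabsys_1(g)\ge\sigma$, there is a smooth degree-one map $A:(\T^n,g)\to\R^n/\Z^n$ with $|dA|\le C(n,\sigma)$.
\end{lemma}

A set with small boundary has an almost well-defined degree.

\begin{lemma}\label{lem:degree}
Let $F$ be a relatively compact open subset of an oriented Riemannian $n$-manifold. Let $f$ be a smooth map to $\T^n$ with $|df|\le L$ on $\overline F$. Then there is an integer $k$ such that
\[
\Big|\int_FJ_f-k\Big|\le\int_{\T^n}|\deg(f,F,y)-k|\,dy\le C(n)L^{n-1}|\partial F|.
\]
\end{lemma}
\begin{proof}
The integer-valued function $\deg(f,F,\cdot)$ represents the current $f_\#[F]$, so its total variation is at most $L^{n-1}|\partial F|$. Apply the $L^1$ Poincar\'e inequality, with $k$ a median.
\end{proof}

For a measure $\m=e^{-\phi}dV_g$, let $\diver_\m$ and $\Delta_\m$ be the weighted divergence and Laplacian. Perelman's weighted scalar curvature \cite{Per} is
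\[
\Scal(g,\m)=\Scal_g+2\Delta\phi-|d\phi|^2.
\]
For a positive function $w$ it satisfies
\begin{equation}\label{eq:weight}
\Scal(g,w\m)=\Scal(g,\m)-2w^{-1}\Delta_\m w+|d\log w|^2.
\end{equation}

\begin{definition}
Set $\gamma_k=4(k+1)/k$. On a Riemannian $k$-manifold we write $\cL_g\ge P$ if
\[
\int\gamma_k|d\zeta|^2+\Scal_g\zeta^2\ge\int P\zeta^2\qquad\text{for all }\zeta\in C^\infty_c.
\]
\end{definition}

Let $k\ge3$ and $a_k=4(k-1)/(k-2)$, so that $a_k-\gamma_k=8/(k(k-2))$. If $\hat g=e^{4\theta/(k-2)}g$ and $\hat\zeta=e^{-\theta}\zeta$, then conformal invariance of the Yamabe operator gives
\begin{multline}\label{eq:conformal}
\int\big(\gamma_k|d\hat\zeta|_{\hat g}^2+\Scal_{\hat g}\hat\zeta^2\big)dV_{\hat g}\\
=\int\big(a_k|d\zeta|^2+\Scal_g\zeta^2-(a_k-\gamma_k)|d\zeta-\zeta\,d\theta|^2\big)dV_g.
\end{multline}
Moreover $\zeta^2dV_g=e^{-4\theta/(k-2)}\hat\zeta^2dV_{\hat g}$.

\begin{lemma}\label{lem:conformal}
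Let $k\ge3$, let $\tau>0$ be smooth, and let $\hat g=\tau^{-2}g$. Then for every $\m$,
\[
\cL_{\hat g}\ge\tau^2\Scal(g,\m)-C(k)|d\tau|_g^2.
\]
\end{lemma}
\begin{proof}
Since $\gamma_k>4$, the integrand on the right of \eqref{eq:conformal} is at least $4|d\zeta|^2+\Scal_g\zeta^2-C\zeta^2|d\log\tau|^2$. Integration by parts gives $\int(2\Delta\phi-|d\phi|^2)\zeta^2\le4\int|d\zeta|^2$.
\end{proof}

\section{An integral cube inequality}\label{sec:cube}
The goal of this section is the following theorem.

\begin{theorem}\label{thm:cube}
For each $k\ge1$ there are $\Lambda_k,c_k>0$ with the following property. Let $(X,g)$ be an oriented Riemannian $k$-manifold without boundary, not necessarily complete or connected. Let $f:X\to(-1,1)^k$ be smooth and proper, of nonzero degree, with $|df|\le1$. If $\Theta\ge0$ is measurable and locally bounded, and $\cL_g\ge\Lambda_k-\Theta$, then
\[
\int_X\Theta^{(k+2)/2}\,dV_g\ge c_k.
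\]
\end{theorem}

We will use the standard regularity theory for local minimizers of $\int_{\partial^*O}\rho+\int_O\varphi$, where $\rho>0$ and $\varphi$ are smooth, in a manifold of dimension $m+1$; see \cite{Maggi,Simon}. The boundary $\Sigma$ is smooth away from a closed set $S$ of Hausdorff dimension at most $m-7$. Rescalings about arbitrary points of $\Sigma$, at scales tending to zero, subconverge to perimeter minimizers in $\R^{m+1}$. Under this convergence, limits of singular points are singular.

\begin{lemma}\label{lem:blowup}
Let $\Sigma$ be such a boundary in a closed manifold $Y^{m+1}$, and suppose $S\ne\emptyset$. Put $\sd=\operatorname{dist}(\cdot,S)$. There is a smooth function $v_0$ on $\Sigma\setminus S$ such that
\[
c\,\sd^{-2}\le v_0\le C\sd^{-2},\qquad|dv_0|\le C\sd^{-3},\qquad-\Delta_\Sigma v_0\ge c\,\sd^{-4}-C,
\]
with constants depending on $\Sigma$ and $Y$.
\end{lemma}
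\begin{proof}
We first claim that there is $\theta>0$ such that, for $z\in S$ and $R\le\theta$, the set $S\cap\overline B_R(z)$ is covered by balls centered on $S$ with radii $r_l\in[\theta R,R/2]$ and $\sum r_l^{m-6}\le R^{m-6}$. Otherwise, rescale a sequence of counterexamples with $\theta\to0$ and pass to a limit. The singular set of the limit in the closed unit ball is compact and $\mathcal H^{m-6}$-null. It is therefore covered by finitely many open balls with $\sum r_l^{m-6}$ as small as we like. These balls eventually cover the rescaled singular sets, and after recentering them we have a contradiction. Iterating the claim shows that $S\cap B_R(z)$ is covered by $C(R/r)^{m-6}$ balls of radius $r$, for all $z\in Y$ and $r\le R$.

Embed $Y$ isometrically in a Euclidean space. Let $r_j=2^{-j}$, let $Z_j$ be a maximal $r_j$-separated subset of $S$, and set
\[
v_0(x)=\sum_{j\ge0}\sum_{z\in Z_j}r_j^{m-5}\big(r_j^2+|x-z|^2\big)^{-(m-3)/2}.
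\]
Summing over dyadic annuli about $x$, the $j$th inner sum is at most $Cr_j\max(r_j,\sd)^{-3}$. Hence $v_0\le C\sd^{-2}$. Each derivative costs at most a factor $C/\sd$, so $v_0$ is smooth and $|dv_0|\le C\sd^{-3}$.

The mean curvature vector of $\Sigma\setminus S$ is bounded. So $t=r_j^2+|x-z|^2$ satisfies $\Delta_\Sigma t\ge2m-C|x-z|$ and $|dt|^2\le4t$, and
\[
-\Delta_\Sigma t^{-(m-3)/2}\ge(m-3)(1-C|x-z|)\,t^{-(m-1)/2}\ge t^{-(m-1)/2}-C.
\]
The errors are summable because $\sum_jr_j^{m-5}\#Z_j<\infty$. One term, with $r_j$ comparable to $\sd$ and $|x-z|\le C\sd$, gives both lower bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
If $k=1$, then $X$ contains an interval of length $2$. Testing with $\zeta=\cos(\pi s/2)$ gives $\int\Theta\zeta^2\ge\Lambda_1-2\pi^2$. The theorem follows with $\Lambda_1=21$ by H\"older's inequality.

Let $k\ge2$, $m=k-1$ and $\Lambda=\Lambda_k=64\Lambda_m+404$. Suppose that $\int\Theta^{(k+2)/2}<c_k$. We will contradict the case of dimension $m$ if $c_k$ is small enough. In Steps 1 and 2, the constants $C$ depend only on $k$.

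\emph{Step 1: the weight.} Let $X_1=f^{-1}((-\frac34,\frac34)^k)$. Let $X_0$ be a compact smooth domain containing $\overline{X_1}$ in its interior. For $\delta>0$, solve
\[
-\gamma_k\Delta w+\big(\Scal-\tfrac\Lambda2\big)w+w^{1+4/k}=\delta\quad\text{in }X_0,\qquad w=0\quad\text{on }\partial X_0.
\]
Zero is a subsolution and large constants are supersolutions, so there is a solution which is positive and smooth in the interior. Multiplying by $w$ and using $\cL_g\ge\Lambda-\Theta$ gives
\[
\frac\Lambda2\int w^2+\int w^{2+4/k}\le\int\Theta w^2+\delta\int w.
\]
By Young's inequality, $\int w^2+w^{2+4/k}\le Cc_k$ when $\delta$ is small. Put
\[
\Theta'=w^{4/k},\qquad\rho=w^{2+2/k}=(\Theta')^{(m+2)/2},\qquad\psi=\log\rho.
\]
Since $2\rho\le w^2+w^{2+4/k}$, we have $\int\rho\le Cc_k$. The equation for $w$ gives
\begin{equation}\label{eq:psi}
\Scal-2\Delta\psi-\tfrac k{k+1}|d\psi|^2=\Scal-\gamma_k\frac{\Delta w}w\ge\frac\Lambda2-\Theta'.
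\end{equation}

\emph{Step 2: the slice.} Let $Y$ be the double of $X_0$. Extend $g$ and the last component $f_k$ smoothly from a neighborhood of $\overline{X_1}$ to $Y$. Then extend $\rho$ to a positive function which is so small away from this neighborhood that $\int_Y\rho(1+|df_k|)\le Cc_k$. Choose $t_0\in(\frac13,\frac12)$ with $\pm t_0$ regular values of $f_k$, and let $h=-20\tan(\pi f_k/2t_0)$ on $\{|f_k|<t_0\}$. On $X_1$ we have $2|dh|\le200+h^2/2$.

Let $O_0=\{f_k<0\}$. Minimize
\[
\int_{\partial^*O}\rho+\int_{O\triangle O_0}|h|\rho
\]
among sets of finite perimeter with $O\triangle O_0\Subset\{|f_k|<t_0\}$. The level sets of $f_k$ near $\pm t_0$ are barriers, so a minimizer exists; see \cite[Section 3]{ChL}, where this part of the argument is independent of the dimension. Let $\Sigma$ be its boundary and $S$ its singular set. Comparison with $\{f_k<t\}$ for $0<t<t_0/2$, and the coarea formula, give
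\begin{equation}\label{eq:area}
\int_\Sigma(\Theta')^{(m+2)/2}\,1_{X_1}\le\int_\Sigma\rho\le Cc_k.
\end{equation}

On $\Sigma'=(\Sigma\setminus S)\cap X_1$, with outer normal $\nu$, we have $H+\psi_\nu=h$. The second variation formula says that for $\eta\in C_c^\infty(\Sigma')$,
\[
\int_{\Sigma'}\rho|d\eta|^2\ge\int_{\Sigma'}\rho\big(|\II|^2+\Ric(\nu,\nu)-\nabla^2\psi(\nu,\nu)+h_\nu\big)\eta^2.
\]
Insert the Gauss equation and $\nabla^2\psi(\nu,\nu)=\Delta\psi-\Delta_\Sigma\psi-H\psi_\nu$. Then put $\zeta=\rho^{1/2}\eta$ and integrate by parts. With $d^\top$ the tangential derivative, this gives
\begin{multline*}
\int_{\Sigma'}2|d\zeta|^2+2\zeta\langle d\zeta,d^\top\psi\rangle+\big(\tfrac12|d^\top\psi|^2+\Scal_\Sigma\big)\zeta^2\\
\ge\int_{\Sigma'}\big(\Scal-2\Delta\psi-\psi_\nu^2+|\II|^2+h^2+2h_\nu\big)\zeta^2.
\end{multline*}
Now use \eqref{eq:psi}, the bound $|\II|^2\ge(h-\psi_\nu)^2/(k-1)$, and the elementary inequality
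\[
-\frac{\psi_\nu^2}{k+1}+\frac{(h-\psi_\nu)^2}{k-1}+h^2\ge\frac{h^2}2.
\]
Let $\lambda=\frac k{k+1}-\frac12$, so that $\gamma_m=2+1/\lambda$ and $1/\lambda\ge2$. Completing the square, we obtain
\begin{equation}\label{eq:slice}
\int_{\Sigma'}\gamma_m|d\zeta|^2+\Scal_\Sigma\zeta^2\ge\int_{\Sigma'}\big(\tfrac\Lambda2-200-\Theta'\big)\zeta^2+2|d\zeta-\lambda\zeta\,d^\top\psi|^2.
\end{equation}

\emph{Step 3: the singular set.} We claim that there is a smooth $v\ge1$ on $\Sigma'$, tending to infinity at $S$, such that $\hat g=v\,g|_{\Sigma'}$ satisfies
\begin{equation}\label{eq:hat}
\cL_{\hat g}\ge\tfrac\Lambda4-101-\Theta'/v,\qquad\sup|d\log v|_{\hat g}<\infty.
\end{equation}
If $S=\emptyset$, take $v=1$. Otherwise $m\ge7$, and we take $v=1+\delta v_0$, with $v_0$ from Lemma~\ref{lem:blowup} and a new small $\delta$. In this step constants may depend on $\Sigma$, but not on $\delta$. Then $|d\log v|_{\hat g}\le C\delta\sd^{-3}v^{-3/2}$ is bounded.

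Apply \eqref{eq:conformal} with $\theta=\frac{m-2}4\log v$. After integration by parts, its right side equals the left side of \eqref{eq:slice} plus
\[
(a_m-\gamma_m)\int(-\Delta_\Sigma\theta-|d\theta|^2)\zeta^2\ge\int\Big(-\frac2m\frac{\Delta_\Sigma v}v-\frac12|d\log v|^2\Big)\zeta^2.
\]
Expanding $\int|d\zeta-\lambda\zeta\,d^\top\psi-\frac12\zeta\,d\log v|^2\ge0$ gives
\[
2\int|d\zeta-\lambda\zeta\,d^\top\psi|^2\ge\int\Big(-\frac{\Delta_\Sigma v}v+\frac12|d\log v|^2-C\frac{|dv|}v\Big)\zeta^2.
\]
The terms $|d\log v|^2$ cancel. By Lemma~\ref{lem:blowup}, the remaining terms add up to at least $c\delta v_0^2/v-C\delta$. For small $\delta$ we conclude that
\[
\cL_{\hat g}\ge\frac1v\Big(\frac\Lambda2-201\Big)+\frac{c\delta v_0^2}{v^2}-\frac{\Theta'}v.
\]
Where $\delta v_0\le1$, the first term is at least $\Lambda/4-101$. Elsewhere the second term is at least $c/4\delta\ge\Lambda$. This proves \eqref{eq:hat}.

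\emph{Step 4: the map.} Let $f'=(f_1,\dots,f_m)$. Choose $y\in(-\frac1{10},\frac1{10})^m$ outside the null set $f'(S\cap\overline{X_1})$, which is a regular value of $f'$ on $X_1$ and on $\Sigma'$. The curve $\{f'=y\}$ crosses $\Sigma$ and the level sets of $f_k$ the same algebraic number of times. So $f'|_{\Sigma'}$ has degree $\pm\deg f$ at $y$.

For small $\alpha>0$ put $\hat f=v^\alpha(f'-y)$, and restrict it to $\hat X=\hat f^{-1}((-\frac12,\frac12)^m)$. This map is proper, because $v\to\infty$ at $S$ while $f'$ stays away from $y$ there. It has degree $\pm\deg f$, and
\[
|d\hat f|_{\hat g}\le v^{\alpha-1/2}+\alpha|\hat f|\,|d\log v|_{\hat g}\le2.
\]
Thus $(\hat X,16\hat g,2\hat f)$ satisfies the hypotheses of the theorem in dimension $m$, with deficit $\Theta'/16v$. By induction and \eqref{eq:area},
\[
c_m\le\int_{\hat X}\Big(\frac{\Theta'}{16v}\Big)^{(m+2)/2}(16v)^{m/2}\,dV_{g|_\Sigma}\le C(k)c_k.
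\]
This is false for small $c_k$.
\end{proof}

\section{Scalar curvature bounds on closed 1-forms}\label{sec:forms}
In this section and the next, $(M,g)=(M_i,g_i)$ are closed oriented manifolds of dimension $n\ge3$, and $A=A_i:M\to\T^n$ are smooth maps, such that
\begin{equation}\label{eq:standing}
\deg A\ne0,\qquad|dA|\le L,\qquad|M|\le V,\qquad\Scal_g\ge-\eps,\qquad0<\eps=\eps_i\to0.
\end{equation}
The degrees are bounded by $L^nV$, so we may assume that they are all equal.

\subsection{Graph deformations}
The next lemma concerns an arbitrary closed manifold with a smooth positive measure. For $t=1$ it gives the graph metric. For $t=\frac12$ it gives a bi-Lipschitz deformation, however large the gradient is.

\begin{lemma}\label{lem:graph}
Let $F$ be a smooth function on $(M,g,\m)$ with values in $\R$ or $\R/\Z$, and let $\kappa>0$. There is a smooth $u$, with $u-F$ real-valued, which minimizes
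\[
\int\Big(W+\frac\kappa2(u-F)^2\Big)d\m,\qquad W=\sqrt{1+|du|^2}.
\]
For $t\in(0,1]$ put $X=t\nabla u/W$, and define a metric $g'$ by $(g')^{-1}=g^{-1}-X\otimes X$. Then
\[
\Scal(g',\m)\ge\Scal(g,\m)+\frac{t^2}{2W^6}|\nabla du|^2-2\kappa|dF|.
\]
If $t=1$, then $g'=g+du^2$. If $t=\frac12$, then $g\le g'\le\frac43g$.
\end{lemma}
\begin{proof}
By convexity it suffices to solve $\diver_\m Y=\kappa(u-F)$, where $Y=\nabla u/W$. The maximum principle bounds $u-F$. We have $\nabla_YY=(g^{-1}-Y\otimes Y)\,d\log W$ and
\[
\diver_\m(\nabla_YY)=\operatorname{tr}\big((\nabla Y)^2\big)+\Ric_\m(Y,Y)+Y(\diver_\m Y),
\]
where $\Ric_\m$ is the Bakry--\'Emery tensor and the trace is nonnegative. At a maximum of $W$ the left side is nonpositive, so $\kappa|du|^2/W\le\kappa|dF|+\sup|\Ric_\m|$. This bounds the gradient. The continuity method, with $dF$ replaced by $s\,dF$ for $0\le s\le1$, now gives a solution, as in \cite{SY81}.

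By continuity it suffices to prove the inequality where $r=|du|\ne0$; it is trivial in the interior of $\{r=0\}$. Write locally $g=r^{-2}du^2+g_u$ and $\m=du\,\m_u$. Let $\nu$, $\II$ and $H$ refer to the level sets of $u$, and let a dot denote the derivative along $\nu$. For a function $\sigma$ set
\[
\cQ(\sigma)=\sigma^2|\II|^2+\big(\diver_\m(\sigma\nu)\big)^2+2\sigma\,\nu\big(\diver_\m(\sigma\nu)\big).
\]
The standard formulas
\begin{align*}
\Scal_g&=\Scal_{g_u}-|\II|^2-H^2-2\dot H-2r\Delta_{g_u}r^{-1},\\
\Delta\phi&=\Delta_{g_u}\phi-\langle d^\top\log r,d^\top\phi\rangle+\ddot\phi+H\dot\phi
\end{align*}
combine to give
\begin{equation}\label{eq:lapse}
\Scal(g,\m)=\Scal(g_u,\m_u)-|d^\top\log r|^2-\cQ(1).
\end{equation}
Put $s=|X|=tr/W$ and $\sigma=\sqrt{1-s^2}$. Passing to $g'$ leaves $g_u$ and $\m_u$ unchanged, and multiplies $r$, $\nu$ and $\II$ by $\sigma$. So \eqref{eq:lapse} holds for $g'$ with $\sigma r$ and $\cQ(\sigma)$ in place of $r$ and $\cQ(1)$. Expanding the definition gives
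\[
\cQ(\sigma)=\sigma^2\cQ(1)+2\nu(\sigma^2)\diver_\m\nu+\nu\nu(\sigma^2)-\dot\sigma^2,
\]
and likewise for $s$. Hence $\cQ(1)-\cQ(\sigma)=\cQ(s)+\dot\sigma^2+\dot s^2$. Also $d\log(\sigma r)=(1-\theta)\,d\log r$, where $\theta=s^2/(W\sigma)^2$ lies in $[s^2/W^2,1)$. Therefore
\[
\Scal(g',\m)-\Scal(g,\m)\ge s^2|\II|^2+\dot s^2+\theta|d^\top\log r|^2+2X(\diver_\m X).
\]
The first three terms are at least $t^2W^{-6}$ times the squared norms of the tangential, normal and mixed blocks of $\nabla du$, respectively. The last term equals $2t\kappa X(u-F)$, which is at least $-2\kappa|dF|$.
\end{proof}

We now return to \eqref{eq:standing}. Let $\m=dV_g$ and $g_0=g$. For $a=1,\dots,n$, apply Lemma~\ref{lem:graph} to $(g_{a-1},\m)$ with $F=A^a$, $\kappa=\eps$ and $t=\frac12$. Call the resulting function and metric $u^a$ and $g_a$; in this section the subscript refers to this construction. Put $u=(u^1,\dots,u^n):M\to\T^n$. Comparison with $A^a$ in the minimization gives
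\begin{equation}\label{eq:L1}
\int_M|du|\le C.
\end{equation}
We have $g\le g_n\le Cg$ and $\Scal(g_n,\m)\ge P-C\eps$, where $P\ge0$ is the sum of the $n$ Hessian terms. The Levi-Civita connections of $g_a$ and $g_{a-1}$ differ by at most $C$ times the norm of the $g_{a-1}$-Hessian of $u^a$. So for each $K$,
\begin{equation}\label{eq:P}
|\nabla du|_g^2\le C(K)P\qquad\text{on }\{|du|\le K\}.
\end{equation}

\subsection{The region where the Hessians are small}
The following function plays the role of the characteristic function of this region.

\begin{lemma}\label{lem:v}
There are $\lambda\in[\eps^{1/2},\eps^{1/4}]$ and a smooth $v:M\to(0,1]$ such that
\begin{gather}
\int v(1-v)\,d\m=o(1),\qquad\int\big(|dv|^2+Pv^2\big)d\m=o(\lambda),\label{eq:v}\\
\Scal\big(g_n,(1+v)\m\big)\ge\frac\lambda2(1-v)+\frac14|dv|_{g_n}^2-C\eps.\label{eq:spread}
\end{gather}
\end{lemma}
\begin{proof}
On $(M,g_n,\m)$ solve $-2\Delta_\m v+Pv=\lambda(1-v)$. The maximum principle gives $0<v\le1$, and \eqref{eq:weight} gives \eqref{eq:spread}. Let $\mu$ be the spectral measure of the function $1$ for the nonnegative operator $-2\Delta_\m+P$. Then
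\[
\int v(1-v)\,d\m=\int\frac{\lambda s}{(\lambda+s)^2}\,d\mu(s).
\]
The integral of the right side against $d\lambda/\lambda$ is at most $V$. So it is at most $4V/|\log\eps|$ for some $\lambda\in[\eps^{1/2},\eps^{1/4}]$. Finally, $\int(2|dv|_{g_n}^2+Pv^2)\,d\m=\lambda\int v(1-v)\,d\m$.
\end{proof}

The complementary region has degree zero. This is the only place where Theorem~\ref{thm:cube} is used.

\begin{proposition}\label{prop:essential}
We have $\int_M(1-v)J_A\,dV_g\to0$.
\end{proposition}
\begin{proof}
We first stretch the interface between the two regions. Let
\[
L'=L+\sqrt n,\qquad R^2=512L'^2\Lambda_n,\qquad T=R\lambda^{-1/2},\qquad\m'=(1+v)\m.
\]
Apply Lemma~\ref{lem:graph} to $(g_n,\m')$ with $F=T(1-v)$, $\kappa=\lambda/8R$ and $t=1$. Write the solution as $Tb$, and put $\bar g=g_n+T^2db^2$. Since $2\kappa T|dv|\le\frac14|dv|^2+\frac\lambda{16}$ and $\eps=o(\lambda)$, we have for large $i$
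\begin{equation}\label{eq:bar}
\Scal(\bar g,\m')\ge\frac\lambda2(1-v)-\frac\lambda8.
\end{equation}
Let $W$ be the area element of this graph. Comparison with $F$ and \eqref{eq:v} give
\[
\int\Big(W-1+\frac R{16}\big(b-(1-v)\big)^2\Big)d\m'\le\frac{T^2}2\int|dv|_{g_n}^2d\m'=o(1).
\]
Thus $b-(1-v)\to0$ in $L^2$, and $\int|db|\le C/T\to0$. Also, sets of $g$-volume $o(1)$ have $\bar g$-volume $o(1)$.

By the coarea formula there is a regular value $b_0\in(\frac14,\frac12)$ such that $B=\{b>b_0\}$ has $|\partial B|_g\to0$. Since $\int v(1-v)\to0$, we have $1_B-(1-v)\to0$ in $L^1$. For the same reason the set
\[
\cB=B\cap\big(\{b<\tfrac34\}\cup\{v>\tfrac12\}\big)
\]
has $|\cB|_{\bar g}\to0$. By Lemma~\ref{lem:degree}, there is an integer $k$ with $\deg(A,B,y)=k$ for all $y$ outside a set of measure $o(1)$, and $\int_BJ_A=k+o(1)$. Suppose that $k\ne0$ along a subsequence.

Fix a smooth $\eta$ on $[0,\infty)$ with $0\le\eta'\le1$, with $\eta(s)=s$ near $0$, and with $\eta=\frac18$ on $[\frac14,\infty)$. Put $\tau=T\eta(b-b_0)$ on $\overline B$, so that $|d\tau|_{\bar g}\le1$. On $B\setminus\cB$ we have $\tau=T/8$, $d\tau=0$ and $\Scal(\bar g,\m')\ge\lambda/8$. By \eqref{eq:bar} and Lemma~\ref{lem:conformal}, the metric $\hat g=L'^2\tau^{-2}\bar g$ on $B$ satisfies
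\[
\cL_{\hat g}\ge\Lambda_n-C\,1_{\cB}.
\]

The same holds on the $\Z^n$-cover determined by $A$, where $A$ lifts to a proper map $\tilde A$ to $\R^n$. For $y\notin\tilde A(\partial\tilde B)$, define
\[
f_y=(\tilde A-y)/\tau\quad\text{on}\quad X_y=\{x\in\tilde B:|\tilde A(x)-y|_\infty<\tau(x)\}.
\]
This is a proper map to $(-1,1)^n$ of degree $\deg(A,B,y)$, and $|df_y|_{\hat g}\le1$. Whenever that degree is $k$, Theorem~\ref{thm:cube} gives
\[
c_n\le C\int_{\tilde\cB\cap X_y}\tau^{-n}\,dV_{\bar g}.
\]
The integral of the right side over $y\in[0,1)^n$ equals $C2^n|\cB|_{\bar g}=o(1)$. This is a contradiction, so $k=0$ for all large $i$.
\end{proof}

\subsection{An almost flat domain}

\begin{proposition}\label{prop:piece}
After passing to a subsequence and possibly reversing the orientation of $M$, there are a flat metric $g_*$ on $\T^n$, an integer $N\ge1$, open sets $E\subset M$ with smooth boundary, and Lipschitz functions $\chi:E\to[0,1]$ of compact support, such that
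\begin{enumerate}[(1)]
\item $u$ preserves orientation on $E$, and $\sup_E|u^*g_*-g|\to0$;
\item $|\partial E|+\int_E\big(|\nabla du|^2+|d\chi|^2+(1-\chi)\big)\to0$;
\item the number of preimages of a point under $u|_E$ converges to $N$ in $L^1(\T^n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G=(\langle du^a,du^b\rangle_g)$, a map from $M$ to the symmetric matrices. By \eqref{eq:L1}, the measures $\mu_i=G_\#(v\,dV_g)$ are tight. We may assume that they converge to $\mu$, and that the signed measures $G_\#(vJ_A\,dV_g)$ converge to $\nu$. Then $|\nu|\le L^n\mu$. By Proposition~\ref{prop:essential}, $\nu$ has total mass $\deg A\ne0$.

Fix a smooth $\eta:[0,1]\to[0,1]$ with $\eta=0$ on $[0,\frac12]$ and $\eta=1$ on $[\frac34,1]$. For a smooth compactly supported function $\beta$ on matrices with $0\le\beta\le1$, put $q=\beta(G)\eta(v)$. By \eqref{eq:P} and \eqref{eq:v},
\begin{equation}\label{eq:q}
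\int|dq|^2+\int_{\{q>0\}}|\nabla du|^2\to0.
\end{equation}
So there is a regular value $t\in(\frac14,\frac12)$ such that $E_\beta=\{q>t\}$ has $|\partial E_\beta|\to0$. Moreover
\[
\int|1_{E_\beta}-v\beta(G)|\le2\mu_i\{0<\beta<1\}+o(1).
\]
Lemma~\ref{lem:degree} now shows that $\nu$ takes an integer value on every cube with $\mu$-null boundary. Repeated subdivision yields a matrix $G_0$ with $k=\nu(\{G_0\})\ne0$.

Let $\beta=\beta_i$ equal $1$ on the $\delta_i$-ball about $G_0$ and be supported in the $2\delta_i$-ball. If $\delta_i\to0$ slowly enough, then \eqref{eq:q} persists and $\mu_i\{0<\beta_i<1\}\to0$. Put $E=E_{\beta_i}$ and $\chi=\max(4q-3,0)$. Then (2) holds, $G\to G_0$ uniformly on $\overline E$, and $\int_EJ_A\to k$. In particular $k$ is an integer.

The maps $A_s=A+s(u-A)$, $0\le s\le1$, have uniformly bounded differentials on $\overline E$. By Lemma~\ref{lem:degree}, $\int_EJ_{A_s}$ is within $o(1)$ of an integer, uniformly in $s$. It is continuous in $s$, so $\int_EJ_u\to k$. Since $|J_u|=\sqrt{\det G}$ and $|E|\le V$, the matrix $G_0$ is positive definite. Let $g_*=G_0^{-1}$. Then $u$ is a local diffeomorphism on $\overline E$ and $u^*g_*-g\to0$ there.

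Choose the orientation so that $k>0$, and discard the components of $E$ on which $u$ reverses orientation. Then (1) and (2) hold, and (3) follows from Lemma~\ref{lem:degree}, with $N\ge k$.
\end{proof}

\section{The Dirac operator and the absence of branching}\label{sec:dirac}
We now assume in addition that $M$ is spin. A branched cover of a flat torus, with a neighborhood of the branch locus removed, satisfies the conclusions of Proposition~\ref{prop:piece}. To exclude this example we must use the scalar curvature of $M\setminus E$ again.

Identify $(\T^n,g_*)$ with $\R^n/\Gamma$, where $\R^n$ is Euclidean. Let $\tilde M$ be the $\Gamma$-cover determined by $u$, and let $\tilde E$ be the preimage of $E$. We lift $u$ to a proper map $\tilde M\to\R^n$. We give $\tilde E$ the flat metric pulled back by $u$, whose norms agree with those of $g$ up to a factor $1+o(1)$.

Put $e=|\nabla du|^2+|d\chi|^2+(1-\chi)$. By the weak-type maximal inequality and Proposition~\ref{prop:piece}, we can choose a bounded sequence of points $y\in\R^n\setminus u(\partial\tilde E)$, each with exactly $N$ preimages in $\tilde E$, such that $x=u-y$ satisfies
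\begin{equation}\label{eq:maximal}
\int_{\tilde E\cap\{|x|<r\}}e\le o(1)\,r^n\qquad\text{uniformly in }r>0.
\end{equation}

Let $\mathcal S=P_{\mathrm{Spin}}\times_{\mathrm{Spin}}(\mathrm{Cl}_n\otimes\C)$ be the Clifford spinor bundle of $(\tilde M,g)$, and let $D$ be its Dirac operator. On $\tilde E$, the $g$-orthonormalization of the coordinate frame of $u$ lifts locally to the spin structure, up to sign. This defines a flat real line bundle $\ell$ and an isometry $\mathcal S|_{\tilde E}=\ell\otimes\Lambda^*\C^n$. Let $D_0=d+d^*$ be the flat operator on this bundle. The connection form of the frame is bounded by $C|\nabla du|$, so
\begin{equation}\label{eq:DD0}
|D\zeta-D_0\zeta|\le o(1)|\nabla\zeta|+C|\nabla du|\,|\zeta|.
\end{equation}

\subsection{A spectral gap at every scale}
For $\omega\ge1$ and compactly supported sections $w$ of $\ell$ over $\tilde E$, consider
\[
Q_\omega(w)=\int_{\tilde E}\big|dw+\omega w\,d(|x|^2/2)\big|^2=\int_{\tilde E}|dw|^2+(\omega^2|x|^2-n\omega)|w|^2.
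\]
The closure of this form has discrete spectrum $0\le\mu_1(\omega)\le\mu_2(\omega)\le\cdots$, and each $\mu_j$ is continuous in $\omega$.

\begin{lemma}\label{lem:gap}
Fix $\theta\in(0,1)$. For all large $i$, there is no $\omega\ge1$ for which $\theta\omega$ is an eigenvalue of $Q_\omega$.
\end{lemma}
\begin{proof}
Suppose otherwise along a subsequence, with $\omega=\omega_i$. Multiply the metrics by $\omega$ and $x$ by $\sqrt\omega$. This preserves \eqref{eq:maximal}, \eqref{eq:DD0} and $\Scal\ge-\eps$, so we may assume that $\omega=1$. Let $w$ be an eigensection with eigenvalue $\theta$ and $\|w\|=1$. Then $\int|dw|^2+|x|^2|w|^2=n+\theta$. The Euclidean Sobolev inequality, applied to the function $z\mapsto(\sum_{x^{-1}(z)}|w|^2)^{1/2}$, gives $\|w\|_{L^{2n/(n-2)}}\le C$.

Let $\hat c(x)=x\wedge{}+\iota_x$, and let $B=D_0+\hat c(x)$ be Witten's deformation \cite{Wit} of $D_0$. Write $\ii=\sqrt{-1}$. If $\zeta=\sum\zeta_j$ is decomposed by degree and its components lie in the domain of $Q_1$, then
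\begin{equation}\label{eq:witten}
\|(B+\ii)\zeta\|^2=\sum_j\big(Q_1(\zeta_j)+(2j+1)\|\zeta_j\|^2\big).
\end{equation}
We claim that there are $H^1$ sections $\zeta$, compactly supported in $\tilde E$, with
\begin{equation}\label{eq:solve}
\|(B+\ii)\zeta-w\|\to0.
\end{equation}

Fix $R,K\ge2$. Let $\Psi$ equal $\hat c(x)$ on $\tilde E\cap\{|x|<R\}$ and zero elsewhere on $\tilde M$, and extend $w$ by zero. Since $\tilde M$ is complete, $D+\Psi$ is self-adjoint. So $\psi=(D+\Psi+\ii)^{-1}w$ satisfies $\|\psi\|\le2$ and $\|D\psi\|\le CR$. The Lichnerowicz formula on all of $\tilde M$ gives
\[
\|\nabla\psi\|^2\le\|D\psi\|^2+\tfrac\eps4\|\psi\|^2\le CR^2.
\]
Fix a cutoff $\alpha$ which equals $1$ on $[0,\frac12]$ and is supported in $[0,1)$. Let $\beta$ equal $1$ on $[0,K]$, vanish on $[K^2,\infty)$, and be affine in the logarithm in between. Put
\[
\vartheta=\chi\,\alpha(|x|/R)\,\beta(|\psi|),\qquad\zeta=\vartheta\psi.
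\]
Then $|\zeta|\le K^2$ and $(D+\hat c(x)+\ii)\zeta=\vartheta w+d\vartheta\cdot\psi$. By \eqref{eq:maximal} and Kato's inequality,
\[
\|d\vartheta\cdot\psi\|\le o(1)+C/R+CR/\log K.
\]
The set $\{|\psi|>K\}$ has volume at most $4/K^2$. So \eqref{eq:maximal} and the bounds on $w$ give
\[
\|(1-\vartheta)w\|\le o(1)+C/R+CK^{-2/n}.
\]
Finally, $\|(D-D_0)\zeta\|=o(1)$ by \eqref{eq:maximal} and \eqref{eq:DD0}. Let $i\to\infty$, then $K\to\infty$, then $R\to\infty$. A diagonal sequence gives \eqref{eq:solve}.

Now $Bw$ is a $1$-form with $\|Bw\|^2=\theta$. Polarizing \eqref{eq:witten} and using \eqref{eq:solve}, we get
\[
(1+\theta)\langle\zeta_0,w\rangle=\langle(B+\ii)\zeta,(B+\ii)w\rangle=-\ii+o(1).
\]
Pairing \eqref{eq:solve} with $w$ gives $\langle\zeta_1,Bw\rangle+\ii\langle\zeta_0,w\rangle=1+o(1)$. Hence $\langle\zeta_1,Bw\rangle=\theta/(1+\theta)+o(1)$, and so $\|\zeta_1\|^2\ge\theta/(1+\theta)^2-o(1)$. Since $w$ is an eigensection, \eqref{eq:witten} yields
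\[
1+o(1)\ge(1+\theta)|\langle\zeta_0,w\rangle|^2+3\|\zeta_1\|^2\ge\frac1{1+\theta}+\frac{3\theta}{(1+\theta)^2}-o(1).
\]
This forces $\theta\ge2$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:ground}
We have $\mu_N(1)\to0$.
\end{corollary}
\begin{proof}
For fixed $i$, the preimage in $\tilde E$ of a small ball about $y$ consists of $N$ disjoint flat balls. Cutting off $e^{-\omega|x|^2/2}$ on each of them shows that $\mu_N(\omega)/\omega\to0$ as $\omega\to\infty$. By Lemma~\ref{lem:gap} and continuity in $\omega$, for each $\theta\in(0,1)$ we have $\mu_N(1)<\theta$ when $i$ is large.
\end{proof}

\subsection{Extracting a single sheet}

\begin{proposition}\label{prop:sheet}
Assume \eqref{eq:standing}, and that $M$ is spin. After passing to a subsequence, there are a flat $n$-torus $(T',g_\infty)$, open sets $U\subset T'$ and smooth embeddings $\iota:U\to M$ such that
\[
|\partial U|+|T'\setminus U|+\sup_U|\iota^*g-g_\infty|\to0.
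\]
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:ground} there are real orthonormal sections $w_1,\dots,w_N\in C_c^\infty(\tilde E,\ell)$ with $Q_1(w_j)\to0$. Let $\mathbf g$ denote the measure $\pi^{-n/2}e^{-|x|^2}dx$, both on $\R^n$ and on $\tilde E$. Put $s=\pi^{n/4}e^{|x|^2/2}(w_1,\dots,w_N)^T$ and $\Pi=ss^T$. Then $\Pi$ is a matrix-valued function on $\tilde E$ with
\[
\int\Pi\,d\mathbf g=I,\qquad\int|d\Pi|\,d\mathbf g\to0.
\]
By the Gaussian Poincar\'e inequality, the sum of $\Pi$ over the fibers of $x$ converges to $I$ in $L^1(\R^n,\mathbf g)$. So, over the complement of a set of $\mathbf g$-measure $o(1)$, each fiber has $N$ points and the values of $s$ there form an almost orthonormal basis of $\R^N$. On such a fiber the values of $\Pi$ have Hilbert--Schmidt norm $1+o(1)$ and mutual distance $\sqrt2+o(1)$.

By compactness of the unit sphere, there is a matrix $\Pi_0$ of norm one such that $\{|\Pi-\Pi_0|<\frac13\}$ has $\mathbf g$-measure at least $c$ along a subsequence. By the coarea formula there is a regular value $t\in(\frac13,\frac12)$ such that
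\[
F=\{|\Pi-\Pi_0|<t\}\Subset\tilde E
\]
has boundary area $o(1)$ over every fixed ball. As in Lemma~\ref{lem:degree}, the number of preimages under $u|_F$ converges in $L^1_{\mathrm{loc}}$ to an integer constant. This constant is at most $1$, since $F$ meets each of the above fibers at most once. It is not $0$, since $\mathbf g(F)\ge c$ and Proposition~\ref{prop:piece}(3) controls the Gaussian tails. So it is $1$.

For $\gamma\in\Gamma$, the same reasoning applies to $F\cap\gamma F$. After passing to a diagonal subsequence, either $|F\triangle\gamma F|\to0$ over every fixed ball, or $|F\cap\gamma F|\to0$ over every fixed ball. The elements of the first kind form a subgroup $\Gamma'$. Translates of $F$ by different cosets are asymptotically disjoint subsets of $\tilde E$, so $\Gamma'$ has index at most $N$. Let $T'=\R^n/\Gamma'$, with its flat metric $g_\infty$.

Let $\mathcal P$ be a translate of a fundamental parallelepiped for $\Gamma'$, with edges $\gamma_1,\dots,\gamma_n$. By Fubini's theorem we can choose the translation, in a bounded set, so that each $F\triangle\gamma_jF$ has area $o(1)$ over $\partial\mathcal P$. The image of $F\cap u^{-1}(\mathcal P)$ in $\tilde E/\Gamma'$ then has perimeter $o(1)$. Approximate it in volume and perimeter by a smooth open set $F'\Subset\tilde E/\Gamma'$, and put
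\[
F''=F'\setminus\bigcup_{0\ne\gamma\in\Gamma/\Gamma'}\gamma\overline{F'}.
\]
Then $|F'\setminus F''|+|\partial F''|\to0$, and $F''$ projects injectively to $M$.

Let $U$ be the set of points of $T'\setminus u(\partial F'')$ with exactly one preimage in $F''$. It is open, $\partial U\subset u(\partial F'')$, and $|T'\setminus U|\to0$. Let $\iota$ be the inverse of $u$ on $U$, followed by the projection to $M$.
\end{proof}

\section{Stability}\label{sec:stability}
It remains to control the length metric and to pass from a pointwise to an integral curvature bound.

\begin{lemma}\label{lem:length}
Let $(T',d)$ be a flat $n$-torus, and let $U=U_i$ be open subsets with $|\partial U|+|T'\setminus U|\to0$. For large $i$ there are compact connected smooth domains $\Omega\subset U$ whose length metrics $\hat d$ satisfy
\[
|\partial\Omega|+|T'\setminus\Omega|+\sup_{\Omega\times\Omega}(\hat d-d)\to0.
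\]
\end{lemma}
\begin{proof}
By a diagonal argument it suffices to fix a small $\delta>0$ and to obtain $\hat d\le d+C\delta$ in place of the convergence of the last term. Cover $\partial U$ by finitely many small open balls with total volume and total boundary area $o(1)$. Removing them from $U$ leaves a compact set $K_0\subset U$ with $|\partial K_0|+|T'\setminus K_0|\to0$.

Put $I(z)=\int_{\partial K_0}d(z,\cdot)^{1-n}$, so that $\int_{T'}I\to0$. By radial projection, the set of $z'\in B_{2\delta}(z)$ for which the segment $[z,z']$ meets $\partial K_0$ has volume at most $CI(z)$. Fix a finite cover of $T'$ by balls of radius $\delta^2$, and choose a point $z_j$ in each ball, independently and uniformly at random. With probability $1-o(1)$, all $z_j$ lie in $K_0$ and have $I(z_j)=o(1)$, and all segments $[z_j,z_l]$ of length at most $2\delta$ lie in $K_0$. Fix such a choice. Subdividing a geodesic into steps of length at most $\delta$ shows that any $z_j$ and $z_l$ are joined by a chain of these segments of length at most $d(z_j,z_l)+C\delta$.

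Let $\varrho$ be the distance to $\{z_j\}$ in the length metric of $K_0$. The segments lie in $\{\varrho\le\delta\}$, and $|K_0\setminus\{\varrho\le2\delta^2\}|\to0$. By the coarea inequality there is $t\in(\delta,2\delta)$ such that the compact set $K=\{\varrho\le t\}$ has $|\partial K|\to0$. Every point of $K$ is joined to some $z_j$ by a path in $K$ of length at most $2\delta$.

Finally, cover $\partial K$ by the interiors of finitely many closed balls in $U$ of radius less than $\delta$. Choose them in general position, each meeting $K$, with total boundary area $o(1)$. Add them to $K$ and round the corners outward. This gives a smooth domain $\Omega$ with $|\partial\Omega|\to0$, in which every point is joined to $K$ by a path of length at most $3\delta$.
\end{proof}

The following theorem implies Theorem~\ref{thm:main}, by Lemma~\ref{lem:map}.

\begin{theorem}\label{thm:general}
Let $n\ge3$. Let $(M_i,g_i)$ be closed spin $n$-manifolds of volume at most $V$, with smooth maps $A_i:M_i\to\T^n$ of nonzero degree such that $|dA_i|\le L$. If $\|\Scal^-_{g_i}\|_{L^{n/2}}\to0$, then the conclusions of Theorem~\ref{thm:main} hold for suitable domains $\Omega_i\subset M_i$.
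\end{theorem}
\begin{proof}
Choose smooth functions $\Theta\ge\Scal_g^-$ and numbers $0<\eps\to0$ with $\|\Theta\|_{L^{n/2}}\le\eps^2$. Solve
\[
-a_n\Delta w-\Theta w=\eps\big(w-w^{\frac{n+2}{n-2}}\big).
\]
The constant $1$ is a subsolution and large constants are supersolutions, so there is a smooth solution $w\ge1$. The metric $\hat g=w^{4/(n-2)}g$ satisfies $\hat g\ge g$ and $\Scal_{\hat g}\ge-\eps$. Multiplying the equation by $w$ and using H\"older's inequality gives
\[
a_n\int|dw|^2+\eps|M|_{\hat g}\le\big(\eps^2+\eps|M|_g^{2/n}\big)|M|_{\hat g}^{(n-2)/n}.
\]
Hence $|M|_{\hat g}-|M|_g\le C\eps$ and $\int|dw|^2\le C\eps$. By the coarea formula there is a regular value $t\in(1+\eps^{1/4},1+2\eps^{1/4})$ such that $\{w\ge t\}$ has $\hat g$-volume and boundary area $o(1)$.

Apply Proposition~\ref{prop:sheet} to $\hat g$, and replace $U$ by $\iota^{-1}\{w<t\}$. The conclusion of that proposition then holds for $g$. Let $\Omega\subset U$ be given by Lemma~\ref{lem:length}, and set $\Omega_i=\iota(\Omega)$ and $\Phi_i=\iota^{-1}$. Since $\iota^*g-g_\infty\to0$ uniformly, $\iota$ changes lengths, areas and volumes by a factor $1+o(1)$. So $|\partial\Omega_i|\to0$, the maps $\Phi_i$ are Gromov--Hausdorff approximations, and they push the volume measures forward to measures converging to that of $T'$.
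\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In (1), the smaller of $|\Omega_i|$ and $|\T^n\setminus\Omega_i|$ is at most $C|\partial\Omega_i|\to0$. Since $|\Omega_i|$ has a positive limit, the claim follows.

For (2), we first check the hypotheses of Theorem~\ref{thm:main}. The volumes are bounded by the Bishop--Gromov theorem. Since $\Scal^-\le nK$, it tends to zero in $L^{n/2}$. To bound the stable systole, fix a point $p$ of the universal cover and let $\mathcal G=\{\gamma\in\pi_1:d(p,\gamma p)<3D\}$. Volume comparison and the lower volume bound give $\#\mathcal G\le C$. The set $\mathcal G$ generates $\pi_1$, with defining relations of the form $\gamma\gamma'=\gamma''$; see \cite[Proposition 5.28]{GroMS}. So there are only finitely many pairs $(\pi_1,\mathcal G)$ up to isomorphism. Subdividing geodesics shows that the word length of $\gamma$ is at most $d(p,\gamma p)/D+1$. In $\Z^n$ the stable word length of nonzero elements has a positive minimum for each finite generating set. Hence $\stabsys_1(g_i)\ge c$.

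Ricci and diameter bounds give a lower bound on the Cheeger constant \cite[Theorem 7.1.13]{Pet}. By (1), $|\T^n\setminus\Omega_i|\to0$, so $\Omega_i$ is $o(1)$-dense by volume comparison. It remains to compare $\hat d_{g_i}$ with $d_{g_i}$. Let $\chi$ be a Lipschitz function which vanishes outside $\Omega_i$ and equals $1$ on $\Omega_i$ away from a thin collar of the boundary, with $\int|d\chi|\to0$. Apply the segment inequality \cite[Theorem 2.11]{CC} to $|d\chi|$. It shows that all pairs of points outside a set of measure $o(1)$ have $\chi=1$ at both points and are joined by a minimizing geodesic along which $\int|d\chi|<1$. Such a geodesic stays in $\Omega_i$.

For fixed $\delta>0$, the $\hat d_{g_i}$-balls of radius $\delta$ have volume bounded below, by Theorem~\ref{thm:main}. So for large $i$ any two of them contain such a pair. Therefore $d_{g_i}\le\hat d_{g_i}\le d_{g_i}+4\delta$ on $\Omega_i$, and the whole tori converge to $(\T^n,g_\infty)$.
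\end{proof}

\end{document}
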